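\documentclass[a4paper,reqno,12pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{problem}{Problem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\ov}{ov}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\allowdisplaybreaks

\title{Sharp Lower Bounds for Sums and Sums of Reciprocals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the optimal exponent in the sum--reciprocal inequality of Elekes,
Nathanson and Ruzsa. For any two sets $A,B$ of $n$ nonzero complex numbers we show that
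\[
|A+B|\,|A^{-1}+B^{-1}|\;\ge\; n^{3-o(1)},
\]
and arithmetic progressions show that $3$ cannot be increased. The original exponent,
for real sets, was $5/2$, and Stevens and Warren raised it to $49/19$. It follows that
both $\max(|A+A|,|A^{-1}+A^{-1}|)$ and $|A+A^{-1}|$ are at least $|A|^{3/2-o(1)}$.
The proof uses no incidence geometry. It combines the product formula of a number field
with two non-independence lemmas for the pair $(X-Y,\,1/Y-1/X)$ and an entropy argument
that recovers the poles of two numbers from their difference.
\end{abstract}

\maketitle

\section{Introduction}

This paper settles the question of the best exponent in the sum--reciprocal inequality.
For finite sets $A,B$ of nonzero numbers write
\[
A+B:=\{a+b: a\in A,\ b\in B\},\qquad A^{-1}:=\{1/a:a\in A\}.
\]
Inversion destroys additive structure, so $A+B$ and $A^{-1}+B^{-1}$ cannot both be small.
This is one of the standard forms of the sum-product phenomenon of Erd\H{o}s and
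Szemer\'edi~\cite{ES}, and it is measured by the exponents $\theta$ for which
\begin{equation}\label{eq:problem}
|A+B|\,|A^{-1}+B^{-1}|\;\gg\; n^{\theta}\qquad\text{whenever } |A|=|B|=n.
\end{equation}
The value $\theta=2$ is trivial. Elekes, Nathanson and Ruzsa~\cite{ENR} deduced
$\theta=5/2$ for real sets from the Szemer\'edi--Trotter theorem, as a case of their
inequality for convex functions, and with it the bound $|A+A^{-1}|\gg|A|^{5/4}$.
Later progress came from combining incidence bounds with higher energies. Up to logarithmic
factors, Li and Roche-Newton~\cite{LR} improved $5/4$ to $24/19$, and Stevens and
Warren~\cite{SW} proved~\eqref{eq:problem} with $\theta=49/19=2.578\ldots$, which gives the
exponent $49/38=1.289\ldots$ for $|A+A^{-1}|$. See Bloom~\cite{Bl} for more recent
refinements of these methods. To our knowledge, no exponent as large as $\theta=8/3$, the
analogue of Solymosi's sum-product bound~\cite{So}, has been obtained, even for integers.

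In the other direction, for $A=B=\{1,\dots,n\}$ the left side of~\eqref{eq:problem} is at most
$2n^3$, so $\theta\le 3$. The following problem was thus left open.

\begin{problem}\label{prob}
Does~\eqref{eq:problem} hold for every $\theta<3$?
\end{problem}

Examples in the integers are not a reliable guide to such questions. Bloom, Sawin,
Schildkraut and Zhelezov~\cite{BSSZ} recently used number fields of large degree to disprove
the sum-product conjecture over $\R$.

\subsection{Main Results}
We answer Problem~\ref{prob} affirmatively in every field of characteristic zero.

\begin{theorem}\label{thm:main}
For every $\ep>0$ there is $c_\ep>0$ such that, if $A$ and $B$ are sets of $n$ nonzero
elements of a field of characteristic zero, then
\begin{equation}\label{eq:main}
|A+B|\,|A^{-1}+B^{-1}|\;\ge\; c_\ep\, n^{3-\ep}.
\end{equation}
The exponent $3$ is best possible.
\end{theorem}

Particular choices of $B$ give the following bounds for a single set.

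\begin{corollary}\label{cor:mobius}
Let $f$ be a M\"obius transformation which is not affine, and let $A\subset\C$ be a finite set
not containing the pole of $f$. Then, for either choice of sign,
\[
|A\pm A|\,|f(A)\pm f(A)|\ge c_\ep|A|^{3-\ep}
\qquad\text{and}\qquad
|A+f(A)|\ge c_\ep^{1/2}|A|^{(3-\ep)/2}.
\]
In particular, for $A\subset\C^\times$, both $\max(|A+A|,|A^{-1}+A^{-1}|)$ and $|A+A^{-1}|$ are
at least $|A|^{3/2-o(1)}$.
\end{corollary}

Indeed, write $f(z)=\alpha+\beta^2/(z+\gamma)$ and $A_0=(A+\gamma)/\beta$. Then
$A=\beta A_0-\gamma$ and $f(A)=\alpha+\beta A_0^{-1}$, and one applies Theorem~\ref{thm:main}
to the pairs $(A_0,\pm A_0)$ and $(A_0,A_0^{-1})$.

Characteristic zero is necessary, as $A=B=\mathbb{F}_p^\times$ shows. Sharpness is claimed only
for the product of the two cardinalities; we do not know whether $3/2$ is optimal for their
maximum or for $|A+A^{-1}|$. Unlike the earlier methods, the proof does not cover general convex
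functions. It also uses compactness, so it gives no explicit value of $c_\ep$.

\subsection{The strategy and further main results}
By a standard specialization (Lemma~\ref{lem:special}) we may work in a number field $F$, over
whose degree we have no control. For a place $v$ of $F$, let $|\cdot|_v$ extend the usual real
or $p$-adic absolute value of $\Q$, and let $w_v=[F_v:\Q_v]/[F:\Q]$. Put $\chi_v=1$ if $v$ is
Archimedean and $\chi_v=0$ otherwise. The only facts from number theory that we need are
(see~\cite[Ch.~1]{BG})
\begin{equation}\label{eq:product}
\sum_v w_v\log|z|_v=0\quad(z\in F^\times),\qquad \sum_v w_v\chi_v=1,
\end{equation}
and the triangle inequality in the form
\begin{equation}\label{eq:triangle}
\log|z\pm z'|_v\le\max(\log|z|_v,\log|z'|_v)+\chi_v .
\end{equation}
For finitely supported real vectors $u,u'$ indexed by the places, define the norm and the
\emph{overlap}
\[
\|u\|:=\sum_v w_v|u_v|,\qquad \ov(u,u'):=\sum_v w_v\min(|u_v|,|u'_v|).
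\]
We write $u^\pm=\max(\pm u,0)$, coordinatewise, and $\ell(z)=(\log|z|_v)_v$. Once a finitely
supported vector $g$, called the \emph{center}, has been chosen, we set
\[
\bar z:=\ell(z)-g .
\]
One may think of $\bar z^+$ and $\bar z^-$ as the poles and the zeros of $z$ relative to $g$.

It is convenient to replace $B$ by $-B$ and to study the two functions
\[
D(a,b):=a-b,\qquad Q(a,b):=\frac1b-\frac1a=\frac{a-b}{ab}.
\]
We argue along sequences. All objects, including $F$, depend on a parameter $n$ tending to
infinity, and asymptotic notation refers to this limit. Call a sequence of pairs of disjoint
sets $A,B\subset F^\times$ \emph{deficient} if there are constants $c,\ep>0$ such that
\[
cn\le|A|,|B|\le n\qquad\text{and}\qquad |A-B|\,|A^{-1}-B^{-1}|\le n^{3-\ep}.
\]
Deficiency is preserved on passing to subsequences, on exchanging $A$ and $B$, and on passing to
subsets containing a fixed positive proportion of the elements. Throughout, $X$ and $Y$ denote
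independent uniform random elements of $A$ and $B$.

Our first structural result says that, in a deficient pair, typical elements of $A$ and $B$ have
almost no zeros or poles at common places.

\begin{theorem}\label{thm:rigid}
Let $(A,B)$ be deficient, and let $\rho\ge1$ satisfy $\|\ell(z)-\ell(z')\|\le\rho$ for all
$z,z'\in A\cup B$. Then there is a center $g$ such that $\|\bar z\|\le2\rho$ for all
$z\in A\cup B$ and
\[
1+\E\ov(\bar X,\bar Y)=o(\rho).
\]
In particular, $\rho\to\infty$.
\end{theorem}

The second says that small overlap is itself incompatible with deficiency.

\begin{theorem}\label{thm:sparse}
Let $(A,B)$ be a sequence of pairs with centers $g$, and suppose that $\|\bar a\|\ge\rho$ for all
$a\in A$, where $\rho\to\infty$. Assume one of the following:
\begin{enumerate}
\item[(a)] $\max_{b\in B}\|\bar b\|=o(\rho)$;
\item[(b)] $\max_{z\in A\cup B}\|\bar z\|=O(\rho)$ and $\E\ov(\bar X,\bar Y)=o(\rho)$.
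\end{enumerate}
Then $(A,B)$ is not deficient.
\end{theorem}

To play these two theorems against each other, we only have to choose the scale $\rho$.

\begin{proof}[\bf Proof of Theorem~\ref{thm:main}]
Suppose that~\eqref{eq:main} fails for some $\ep>0$ and every $c_\ep$. Applying
Lemma~\ref{lem:special}, replacing $B$ by $-B$ and passing to disjoint subsets of size
$\lfloor n/2\rfloor$, we obtain a deficient sequence $(A,B)$.

Let $\rho-1$ be the infimum of those $r\ge0$ for which some $g$ satisfies $\|\ell(a)-g\|\le r$
for at least half of the elements $a\in A$. Fix a center $g_0$ which does this for $r=\rho$.
Let $r_B$ be a median of $\|\ell(Y)-g_0\|$, and let $r_A$ be an upper quartile of
$\|\ell(X)-g_0\|$. Along a subsequence one of three cases occurs.

If $r_B/\rho\to\infty$, keep the elements of $A$ within distance $\rho$ of $g_0$ and the elements
of $B$ at distance at least $r_B$. This contradicts Theorem~\ref{thm:sparse}(a), with the roles
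of $A$ and $B$ exchanged.

If $r_B=O(\rho)$ and $r_A/\rho\to\infty$, keep the elements of $A$ at distance at least $r_A$
from $g_0$ and the elements of $B$ within distance $r_B$. This again contradicts
Theorem~\ref{thm:sparse}(a).

Finally, suppose that $r_A,r_B=O(\rho)$. Let $A'$ and $B'$ consist of the elements within
distance $r_A$ and $r_B$ of $g_0$, so that $|A'|\ge\frac34|A|$ and $|B'|\ge\frac12|B|$.
Theorem~\ref{thm:rigid} shows that $\rho\to\infty$, and it provides a new center $g$ for which
$\|\bar z\|=O(\rho)$ on $A'\cup B'$ and the mean overlap on $A'\times B'$ is $o(\rho)$.
Eventually $\rho/2<\rho-1$, so fewer than half of the elements of $A$ have
$\|\bar a\|\le\rho/2$. Hence $A''=\{a\in A':\|\bar a\|>\rho/2\}$ has at least $\frac14|A|$
elements, and the mean overlap on $A''\times B'$ is still $o(\rho)$. The deficient sequence
$(A'',B')$ contradicts Theorem~\ref{thm:sparse}(b).
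\end{proof}

The idea of writing $-\log|z-z'|_v$ through positive semidefinite kernels at every place, and then
summing by the product formula, is not ours. It is the mechanism of the recent machine-found bound
in the Erd\H{o}s--Tur\'an problem on prime factors of sums, which Lu~\cite{Lu} adapted to number
fields in order to count dot products. See also the weak pinned distance theorem~\cite{OAI}, to
which we owe the idea of comparing a fibre over a pinned point with the whole set. The difficulty
specific to our problem is that the factor $ab=D/Q$ has no multiplicative structure to rely on.
Lemmas~\ref{lem:complex}, \ref{lem:tropical}, \ref{lem:count} and~\ref{lem:decode} deal with
this factor.

\subsection{Organization of the paper}
Theorem~\ref{thm:rigid} is proved in Section~\ref{sec:rigid} and Theorem~\ref{thm:sparse} in
Section~\ref{sec:sparse}. Neither section uses the results of the other. The specialization
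argument is recalled in the Appendix.

\section{Rigidity of valuations}\label{sec:rigid}

In this section we prove Theorem~\ref{thm:rigid}. We show that deficiency makes $|D|_v$ and
$|Q|_v$ nearly independent at most places, and that they can be independent only in a degenerate
situation.

\subsection{Two non-independence lemmas}
The first lemma will be applied at the Archimedean places.

\begin{lemma}\label{lem:complex}
Let $U,V$ be independent, identically distributed random variables in $\C^\times$ with $U\ne V$
almost surely. Then $|U-V|$ and $|1/U-1/V|$ are not independent.
\end{lemma}

\begin{proof}
Put $\xi=|U-V|$ and $\zeta=|1/U-1/V|=\xi/|UV|$, and suppose that they are independent. Let
$\tau(r)=\PP(|U|>r)$. Covering a large disc by small squares and using Cauchy--Schwarz gives
$\PP(\zeta\le s)\gg s^2$ for $0<s\le1$. Fix $s_0>0$ with $\PP(\xi>s_0)>0$. If $\xi>s_0$ and
$\zeta\le s_0/r^2$, then $|UV|>r^2$. Independence therefore gives $\tau(r)\gg r^{-4}$ for large $r$.

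In particular $\tau$ does not decay exponentially. So for each integer $k\ge1$ there is
$r_k\ge2k$ with $\tau(r_k-k)\le(1+1/k)\tau(r_k+k)$. As $k\to\infty$,
\begin{equation}\label{eq:tail}
\PP(\xi>r_k)\ge2\tau(r_k+k)\,\PP(|U|\le k)=(2-o(1))\,\tau(r_k).
\end{equation}

Now fix $s>0$. If $\xi>r_k$ and $\zeta>s$, then $\max(|U|,|V|)>r_k/2$, and so
$1/\min(|U|,|V|)>s-2/r_k$. For large $k$ this gives $\min(|U|,|V|)\le k$ and hence
$\max(|U|,|V|)>r_k-k$. Thus
\[
\PP(\xi>r_k)\,\PP(\zeta>s)\le2\tau(r_k-k)\,\PP(1/|U|>s-2/r_k).
\]
Comparing with~\eqref{eq:tail}, we get $\PP(\zeta>s)\le\PP(1/|U|\ge s)$ for all $s>0$. Taking
limits from the right,
\[
\PP(\zeta>s)\le\PP(1/|U|>s)\qquad(s>0).
\]
However, our assumptions are invariant under $(U,V)\mapsto(1/U,1/V)$, which exchanges $\xi$ and
$\zeta$. So~\eqref{eq:tail} also provides numbers $s_k$ with
$\PP(\zeta>s_k)\ge(2-o(1))\PP(1/|U|>s_k)>0$, a contradiction.
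\end{proof}

The second lemma is the ultrametric counterpart of the first.

\begin{lemma}\label{lem:tropical}
Let $x,y,d$ be real random variables, with $x,y$ independent and identically distributed. Suppose
that $\max(x,y,d)$ is almost surely attained at least twice. If $d$ and $q:=d-x-y$ are independent,
then $x$ is almost surely constant.
\end{lemma}

\begin{proof}
Suppose that $x$ has essential infimum and supremum $L_-<L_+$, possibly infinite. Let
$\pi_\pm=\PP(x=L_\pm)$, so that $\pi_\pm<1$ and $\pi_++\pi_-\le1$.

If $x=y$ then $d+q=2(d-x)\le0$. If $x\ne y$ then $d=\max(x,y)$ and $q=-\min(x,y)$. Hence, for
$L_-<s\le t<L_+$,
\begin{equation}\label{eq:two}
\PP(d>t)\,\PP(q>-s)=\PP(d>t,\ q>-s)=2\,\PP(x>t)\,\PP(x<s).
\end{equation}
We claim that
\[
\liminf_{t\uparrow L_+}\frac{\PP(d>t)}{\PP(x>t)}\ge2-\pi_+ .
\]
If $\pi_+=0$, this follows from $\PP(d>t)\ge2\PP(x>t)\PP(x\le t)$. If $\pi_+>0$, the event
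$d=L_+$ has positive probability, and on it $q\ge-L_+$. By independence, $q\ge-L_+$ almost surely.
Then $x=y=L_+$ forces $d=L_+$. So $\PP(d=L_+)\ge\PP(\max(x,y)=L_+)=\pi_+(2-\pi_+)$, and the claim
follows.

The triple $(-x,-y,q)$ satisfies the same hypotheses as $(x,y,d)$. Therefore
$\liminf_{s\downarrow L_-}\PP(q>-s)/\PP(x<s)\ge2-\pi_-$ as well. Now~\eqref{eq:two} gives
\[
2\ge(2-\pi_+)(2-\pi_-)=2+2(1-\pi_+-\pi_-)+\pi_+\pi_->2,
\]
which is absurd.
\end{proof}

\subsection{Local dependence}
For the rest of the section, $(A,B)$ and $\rho$ are as in Theorem~\ref{thm:rigid}. Let $g_v$ be a
median of $\log|X|_v$. Since medians minimize the mean absolute deviation, we have
$\E\|\bar X\|\le\E\|\ell(X)-\ell(a)\|\le\rho$ for any $a\in A$. Hence $\|\bar z\|\le2\rho$ on
$A\cup B$.

At a place $v$, which we often omit from the notation, define
\[
x=\bar X_v,\quad y=\bar Y_v,\quad d=\log|X-Y|_v-g_v,\quad
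q=\log|Q(X,Y)|_v+g_v=d-x-y,
\]
and
\[
m=\min(|x|,|y|),\qquad h=\chi+\E(|x|+|y|+|d|).
\]
By~\eqref{eq:triangle}, each of $x,y,d$ exceeds the maximum of the other two by at most $\chi$.
In particular $d^+\le x^++y^++\chi$. Also $\sum_vw_vd_v=\sum_vw_vx_v$ by~\eqref{eq:product}.
Since $|d|=2d^+-d$, we obtain
\begin{equation}\label{eq:budget}
\sum_vw_v|d_v|\le12\rho\quad\text{pointwise},\qquad\text{and hence}\qquad
\sum_vw_vh_v=O(\rho).
\end{equation}
Only finitely many $h_v$ are nonzero. The independence of $X$ and $Y$ gives the second moment bound
\begin{equation}\label{eq:second}
\E m^2\le\E|x|\cdot\E|y|\le h^2 .
\end{equation}
We also need the fact that $D$ and $Q$ have nearly the same zeros:
\begin{equation}\label{eq:zeros}
|d^--q^-|\le2m+\chi .
\end{equation}
Indeed, if $|x-y|\le\chi$ then $|d-q|=|x+y|\le2m+\chi$. Otherwise
$d\ge\max(x,y)-\chi\ge-m-\chi$ and $q\ge-\min(x,y)-\chi\ge-m-\chi$, so both $d^-$ and $q^-$ lie in
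$[0,m+\chi]$.

Let $\kappa(u)=\one_{u\le0}$ if $v$ is non-Archimedean, and $\kappa(u)=1/(1+e^{2u})$ if $v$ is
Archimedean, with $\kappa(-\infty)=1$. For $t\in\R$ the kernel
\[
k_t(z,z'):=\kappa(\log|z-z'|_v-g_v-t)
\]
is positive semidefinite on $F$. In the first case it is the indicator of an equivalence relation.
In the second it is a mixture of Gaussian kernels, because
\begin{equation}\label{eq:gauss}
\frac1{1+|z|^2}=\int_0^\infty e^{-s}e^{-s|z|^2}\,ds .
\end{equation}
So $k_t(z,z')=\langle\Phi_t(z),\Phi_t(z')\rangle$ for unit vectors $\Phi_t(z)$ in a real Hilbert
space, whose norm we denote by $\|\cdot\|_2$. Define
\[
\Delta_v(t):=\|\E\Phi_t(X)-\E\Phi_t(Y)\|_2^2+\Var\big(\E[\kappa(d-t)\mid Q(X,Y)]\big).
\]
The first term measures how far $X$ and $Y$ are from being identically distributed at scale $t$.
The second measures the dependence between $|D|_v$ and $Q$. By Cauchy--Schwarz, for every
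function $\psi$ with $|\psi|\le1$,
\begin{equation}\label{eq:cov}
\Cov(\kappa(d-t),\psi(q))^2\le\Delta_v(t),\qquad
\big(\E\kappa(x-t)-\E\kappa(y-t)\big)^2\le\Delta_v(t),
\end{equation}
where the second bound comes from taking the inner product with $\Phi_t(0)$.

\begin{lemma}\label{lem:local}
Let $M\to\infty$, and let $v$ be a sequence of places with $h_v>0$ and
$\int_{-M}^M\Delta_v(h_vt)\,dt\to0$. Then $\chi_v+\E m_v=o(h_v)$.
\end{lemma}

\begin{proof}
We first show that $\chi/h\to0$. Otherwise, along a subsequence, $v$ is Archimedean and
$1\le h=O(1)$. Regard $F$ as a subfield of $\C$ by means of $v$. As $x,y,d$ are bounded in $L^1$,
along a further subsequence $e^{-g_v}(X,Y)$ converges in law to a pair $(U,V)$ of independent
variables in $\C^\times$ with $U\ne V$ almost surely.

Let $\sigma$ be the difference of the laws of $U$ and $V$. Since $\Delta_v\to0$ in $L^1$ on
bounded intervals, Fatou's lemma and~\eqref{eq:cov} give
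\[
\iint\frac{d\sigma(z)\,d\sigma(z')}{1+e^{-2t}|z-z'|^2}=0,\qquad
\Cov\Big(\frac1{1+e^{-2t}|U-V|^2},\ \psi\big(|1/U-1/V|\big)\Big)=0
\]
for every bounded continuous $\psi$. These identities hold for almost every $t$, and so for every
$t$ by continuity. Gaussian kernels are strictly positive definite, so the first identity
and~\eqref{eq:gauss} give $\sigma=0$. A finite signed measure on $(0,\infty)$ is determined by its
Stieltjes transform, so the second identity shows that $|U-V|$ and $|1/U-1/V|$ are independent.
This contradicts Lemma~\ref{lem:complex}.

Next, $(x,y,d)/h$ is bounded in $L^1$. Let $(\hat x,\hat y,\hat d)$ be any subsequential limit in
law. Then $\hat x$ and $\hat y$ are independent, and since $\chi/h\to0$, the maximum of
$\hat x,\hat y,\hat d$ is attained at least twice. Moreover $\kappa(hu)\to\one_{u\le0}$ uniformly
outside every neighborhood of $0$. Apply~\eqref{eq:cov} at the point $ht$, with test function
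$\psi(q/h)$ for a bounded continuous $\psi$. Fatou's lemma gives, for almost every $t$,
\[
\PP(\hat x\le t)=\PP(\hat y\le t),\qquad
\Cov\big(\one_{\hat d\le t},\ \psi(\hat d-\hat x-\hat y)\big)=0 .
\]
By Lemma~\ref{lem:tropical}, $\hat x$ is constant. This constant is $0$, because $0$ is a median
of $x$. Thus $m/h\to0$ in probability, and by~\eqref{eq:second} also in mean.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:rigid}}
Deficiency enters only through the following estimate, which is proved in the next subsection.

\begin{proposition}\label{prop:variance}
There is a sequence $M\to\infty$ such that
\[
\sum_vw_v\int_{-Mh_v}^{Mh_v}\Delta_v(t)\,dt=o(\rho).
\]
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:rigid}]
Let $\delta_v=\int_{-M}^M\Delta_v(h_vt)\,dt$. By Proposition~\ref{prop:variance} we have
$\sum_vw_vh_v\delta_v\le\delta^2\rho$ for some positive sequence $\delta\to0$. Always
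$\chi_v+\E m_v\le h_v$, and the places with $\delta_v>\delta$ contribute at most $\delta\rho$ to
$\sum_vw_vh_v$. At the remaining places $\chi_v+\E m_v=o(h_v)$ uniformly, as one sees by applying
Lemma~\ref{lem:local} to the worst of them. By~\eqref{eq:product} and~\eqref{eq:budget},
\[
1+\E\ov(\bar X,\bar Y)=\sum_vw_v(\chi_v+\E m_v)=o(\rho).\qedhere
\]
\end{proof}

\subsection{Proof of Proposition~\ref{prop:variance}}

\begin{proof}
{\bf Step 1.} (Resampling).
Given $(X,Y)$, choose $(X_1,Y_1)$ uniformly among the pairs in $A\times B$ with $X_1-Y_1=X-Y$,
and put $W=Q(X_1,Y_1)$. The pair $(X_1,Y_1)$ is uniform on $A\times B$. Consequently
\begin{equation}\label{eq:law}
(X-Y,\,W)\quad\text{has the same law as}\quad(X-Y,\,Q(X,Y)).
\end{equation}
Let $(Y',X_1',Y_1')$ be a conditionally independent copy of $(Y,X_1,Y_1)$ given $(X,W)$.
Symmetrically, let $X'$ be a conditionally independent copy of $X$ given $(Y,W)$. We claim that
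\begin{equation}\label{eq:eta}
\eta:=\PP(Y'=Y)+\PP(X'=X)\to0 .
\end{equation}

Let $r(s)$ be the number of pairs in $A\times B$ with difference $s$, and let $p$ denote probability
mass functions. The values of $D$ and $Q$ are nonzero and determine $a-b$ and $ab$, so they leave at
most two choices for $(a,b)$. Hence
\[
p(X,Y,W)\le\frac{2}{|A||B|\,r(X-Y)} .
\]
For fixed $\gamma>0$, each of the inequalities
\[
r(X-Y)\ge\frac{\gamma|A||B|}{|A-B|},\qquad p(X,W)\ge\frac{\gamma}{|A|\,|A^{-1}-B^{-1}|}
\]
fails with probability at most $\gamma$. By deficiency,
\[
\PP(Y'=Y)=\E\,\frac{p(X,Y,W)}{p(X,W)}
\le2\gamma+\frac{2|A-B|\,|A^{-1}-B^{-1}|}{\gamma^2|A||B|^2}=2\gamma+o(1).
\]
The same holds for $X'$, which proves~\eqref{eq:eta}. Choose $M\ge4$ with $M\to\infty$ and
$M\eta\to0$.

{\bf Step 2.} (Three ranges of scales).
Put $e_Y=\log|Y-Y'|_v-g_v$ and $e_X=\log|X-X'|_v-g_v$. The product formula gives
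\begin{equation}\label{eq:sumzero}
\sum_vw_v\Lambda_v=0,\qquad
\Lambda_v:=\E\big[(d-e_Y)\one_{Y'\ne Y}+(d-e_X)\one_{X'\ne X}\big].
\end{equation}
If $h_v=0$, then $v$ is non-Archimedean and $x=y=d=0$, so $\Lambda_v\ge0$. Now fix a place with
$h>0$ and put $K=Mh$. Define
\[
\Psi(s)=\int_{-K}^K\kappa(s-t)\,dt\in[0,2K],\qquad
\phi(s)=\int_{-\infty}^s(1-\kappa(u))\,du .
\]
Thus $\phi(s)$ is $s^+$ or $\frac12\log(1+e^{2s})$. It is nonnegative, nondecreasing and
$1$-Lipschitz, and $\phi(-K/2)\le\chi/M$. Comparing derivatives and the values at $s=0$, we see that
\[
-s=\Psi(s)+\phi(-s-K)-\phi(s-K)-K .
\]
Hence, for $e\in\{e_X,e_Y\}$ finite,
\begin{equation}\label{eq:split}
d-e=\big[\Psi(e)-\Psi(d)\big]+\big[\phi(-e-K)-\phi(-d-K)\big]+\big[\phi(d-K)-\phi(e-K)\big].
\end{equation}
Write $\Lambda_v=\Lambda_v^{\rm mid}+\Lambda_v^{\rm small}+\Lambda_v^{\rm large}$ for the
corresponding decomposition. The implied constants in Steps 3--5 are absolute.

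{\bf Step 3.} (Middle scales).
Fix $t$ and set
\[
\mathbf a=\E\Phi_t(X),\quad\mathbf b=\E\Phi_t(Y),\quad
\alpha=\E[\Phi_t(X)\mid Y,W],\quad\beta=\E[\Phi_t(Y)\mid X,W].
\]
The definition of $X',Y'$ and the independence of $X,Y$ give
\begin{equation}\label{eq:varid}
\E\big[k_t(X,X')+k_t(Y,Y')-2k_t(X,Y)\big]
=\E\|\alpha-\mathbf a\|_2^2+\E\|\beta-\mathbf b\|_2^2+\|\mathbf a-\mathbf b\|_2^2 .
\end{equation}
On the other hand,
\[
\E[k_t(X,Y)\mid W]-\langle\mathbf a,\mathbf b\rangle
=\E\big[\langle\Phi_t(X),\beta-\mathbf b\rangle+\langle\alpha-\mathbf a,\mathbf b\rangle\,\big|\,W\big].
\]
So the variance of $\E[k_t(X,Y)\mid W]$ is at most
$2\E\|\alpha-\mathbf a\|_2^2+2\E\|\beta-\mathbf b\|_2^2$. By~\eqref{eq:law}, this variance is the
second term of $\Delta_v(t)$. Thus~\eqref{eq:varid} is at least $\frac12\Delta_v(t)$. Integrating
over $t$ and removing the events $Y'=Y$ and $X'=X$, we obtain
\begin{equation}\label{eq:mid}
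\Lambda_v^{\rm mid}\ge\frac12\int_{-K}^K\Delta_v(t)\,dt-2Mh\eta .
\end{equation}

{\bf Step 4.} (Small scales).
Let $d'=\log|X-Y'|_v-g_v$, and let $m_1,m_1'$ be the values of $m$ at the pairs $(X_1,Y_1)$ and
$(X_1',Y_1')$. Both pairs are uniform on $A\times B$. Their differences are $X-Y$ and $X-Y'$, and
they have the same value of $Q$. By~\eqref{eq:zeros},
\[
|d^--(d')^-|\le2m_1+2m_1'+2\chi .
\]
Since $e_Y\le\max(d,d')+\chi$, we deduce that $e_Y^-\ge d^--2m_1-2m_1'-3\chi$. Also
$\phi(-d-K)\le\phi(d^--K)$ and $\phi(-e_Y-K)\ge\phi(e_Y^--K)-\chi$. Finally,
$\phi(-d-K)\le\chi/M$ when $d\ge-K/2$. Together these give, on the event $Y'\ne Y$,
\[
\phi(-d-K)-\phi(-e_Y-K)\le\frac{\chi}{M}+(2m_1+2m_1'+4\chi)\one_{d<-K/2}.
\]
By Markov's inequality, $\PP(d<-K/2)\le2/M$. So by~\eqref{eq:second} and Cauchy--Schwarz the right
side has mean $O(h/\sqrt M)$. The same argument applies to $e_X$, and therefore
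\begin{equation}\label{eq:small}
\Lambda_v^{\rm small}\ge-O(h/\sqrt M).
\end{equation}

{\bf Step 5.} (Large scales).
Let $Z=\phi(x+\chi-K)+\phi(y+\chi-K)$. By~\eqref{eq:triangle}, and because $X',Y'$ are distributed
as $X,Y$,
\[
\E\big[\phi(e_X-K)+\phi(e_Y-K)\big]\le2\,\E Z .
\]
We claim that
\[
Z\le\phi(d-K)+\frac{2\chi}{M}+(2m+7\chi)\one_{\max(x,y)+\chi>K/2}.
\]
This is clear when the indicator vanishes. Otherwise assume, by symmetry, that $x\ge y$. Then
$y\le m$, so $\phi(y+\chi-K)\le m+2\chi$. Moreover $x\le\max(d,y)+\chi$, so
\[
\phi(x+\chi-K)\le\phi(d+2\chi-K)+\phi(y+2\chi-K)\le\phi(d-K)+m+5\chi,
\]
and the claim follows. The event in the indicator has probability at most $2/M$.
Using~\eqref{eq:second} again, we get $\E Z\le\E\phi(d-K)+O(h/\sqrt M)$. Since
$\phi(d-K)\le|d|+\chi$, this yields
\begin{equation}\label{eq:large}
\Lambda_v^{\rm large}\ge-O(h/\sqrt M)-\E\big[(|d|+\chi)(\one_{Y'=Y}+\one_{X'=X})\big].
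\end{equation}

Now insert~\eqref{eq:mid}, \eqref{eq:small} and~\eqref{eq:large} into~\eqref{eq:sumzero}. The two
bounds in~\eqref{eq:budget} give
\[
\sum_vw_v\int_{-Mh_v}^{Mh_v}\Delta_v(t)\,dt=O\big((M^{-1/2}+M\eta)\rho\big)=o(\rho).\qedhere
\]
\end{proof}

\section{Sets with small overlap}\label{sec:sparse}

We now prove Theorem~\ref{thm:sparse}. When the overlap is small, the poles of $D(a,b)$ are
essentially those of $a$ together with those of $b$. Precisely,
\begin{equation}\label{eq:poles}
\big\|(\ell(a-b)-g)^+-\bar a^+-\bar b^+\big\|\le2\ov(\bar a,\bar b)+1 .
\end{equation}
To see this, let $x,y,d$ be the coordinates of $\bar a$, $\bar b$, $\ell(a-b)-g$ at a place, with
$x^+\ge y^+$, say. Then~\eqref{eq:triangle} gives $x^+-y^+-\chi\le d^+\le x^++\chi$, and
$y^+\le\min(|x|,|y|)$. Summing over the places proves~\eqref{eq:poles}.

We will use the \emph{inversion symmetry} $(A,B,g)\mapsto(A^{-1},B^{-1},-g)$. It exchanges $D$
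with $-Q$ and poles with zeros, and it preserves norms and overlaps.

\subsection{A counting lemma}
Suppose that $D$ also tells us which poles belong to $a$ and which to $b$, and that $Q$ does the
same for the zeros. Then the desired bound follows from the product formula. For a pair
$\pi=(a,b)$ put $R(\pi)=\|\bar a\|+\|\bar b\|$.

\begin{lemma}\label{lem:count}
Let $|A|,|B|\le n$, and let $G\subseteq A\times B$ satisfy
$1+\ov(\bar a,\bar b)\le R(\pi)/20$ for all $\pi=(a,b)\in G$. Let $\sim_+$ and $\sim_-$ be
equivalence relations on $G$ with $N_+$ and $N_-$ classes, such that $D$ is constant on the classes
of $\sim_+$ and $Q$ is constant on the classes of $\sim_-$. Suppose, for both signs, that
$\pi=(a,b)\sim_\pm\pi'=(a',b')$ implies
\begin{equation}\label{eq:close}
\|\bar a^\pm-(\bar a')^\pm\|+\|\bar b^\pm-(\bar b')^\pm\|\le\tfrac1{20}\max(R(\pi),R(\pi')).
\end{equation}
Then $|G|^2\le32\,nN_+N_-$.
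\end{lemma}

\begin{proof}
For each $\pi\in G$, one of the four numbers $\|\bar a^\pm\|$, $\|\bar b^\pm\|$ is at least
$R(\pi)/4$. Exchanging $A$ with $B$ and inverting if necessary, we may assume that the set
$G'=\{\pi\in G:\|\bar a^-\|\ge R(\pi)/4\}$ has at least $|G|/4$ elements. By Cauchy--Schwarz there
are at least $|G'|^2/(2N_+)$ couples $(\pi_0,\pi)\in G'\times G'$ with $\pi_0\sim_+\pi$ and
$R(\pi_0)\le R(\pi)$. It suffices to show that such a couple is determined by the first coordinate
$a_0$ of $\pi_0$ and the $\sim_-$ class of $\pi$.

Let $(\pi_0,\pi)$ and $(\pi_0',\pi')$ have the same data. Write $\pi=(a,b)$ and $\pi'=(a',b')$, and
assume that $R(\pi')\le R(\pi)=:R$. Comparing both $a$ and $a'$ with $a_0$, we get
from~\eqref{eq:close}
\begin{equation}\label{eq:errors}
\|\bar a^+-(\bar a')^+\|\le\frac{2R}{20},\qquad
\|\bar a^--(\bar a')^-\|+\|\bar b^--(\bar b')^-\|\le\frac{R}{20}.
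\end{equation}
Suppose that $a\ne a'$. Since $Q(\pi)=Q(\pi')$, we have
\[
z:=\frac1a-\frac1{a'}=\frac1b-\frac1{b'}\ne0 .
\]
Let $x,x',y,y'$ be the coordinates of $\bar a,\bar a',\bar b,\bar b'$ at a place $v$.
Apply~\eqref{eq:triangle} to both expressions for $z$, and use
$\max(s,t)\ge s^+-\min(s^-,t^-)$. This gives
\begin{align*}
-\log|z|_v-g_v+\chi_v&\ge\max\big(\min(x,x'),\min(y,y')\big)\\
&\ge x^+-\min(x^-,y^-)-|x^+-(x')^+|-|x^--(x')^-|-|y^--(y')^-| .
\end{align*}
Sum over $v$ with the weights $w_v$. By the product formula for $z$ and for $a$, the left side sums
to $\|\bar a^+\|-\|\bar a^-\|+1$. Using~\eqref{eq:errors}, we find
\[
\frac R4\le\|\bar a^-\|\le1+\ov(\bar a,\bar b)+\frac{3R}{20}\le\frac R5,
\]
which is impossible as $R\ge20$. Hence $a=a'$, and then $b=b'$. Now $\pi_0$ and $\pi_0'$ have the
same first coordinate and the same value of $D$, so they are equal.
\end{proof}

\subsection{Separating the poles}
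We next show that $o(\log n)$ additional bits suffice to split the poles of $D$ between $a$ and
$b$. Below, $H$ is Shannon entropy with the natural logarithm. The proof uses two familiar devices:
revealing a few coordinates of a random vector until the others become predictable, as in the
pinning lemma~\cite{Mo}, and the chain rule argument behind Shearer's inequality~\cite{CGFS}.

\begin{lemma}\label{lem:decode}
Suppose that $|A|\le n$, that $\rho\to\infty$, and that condition \textup{(b)} of
Theorem~\ref{thm:sparse} holds. Then there are a function $T$ of $X$ and a vector-valued function
$\xi$ of $(X-Y,T)$ such that
\[
H(T\mid X-Y)=o(\log n),\qquad\E\|\bar X^+-\xi\|=o(\rho).
\]
\end{lemma}

\begin{proof}
{\bf Step 1.} (Poles as sets).
Let $\Omega$ be the set of pairs $(v,t)$ with $v$ a place and $t>0$, with the measure
$\nu=\sum_vw_v\,dt$. Consider the random subsets
\[
S=\{t<\bar X_v-\chi_v\},\qquad U=\{t<\bar Y_v\},\qquad V=\{t<\log|X-Y|_v-g_v\}.
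\]
They are functions of $X$, of $Y$ and of $X-Y$ respectively, and each has measure $O(\rho)$.
By~\eqref{eq:triangle},
\begin{equation}\label{eq:sets}
S\setminus U\subseteq V,\qquad\nu\big(V\setminus(S\cup U)\big)\le2 .
\end{equation}
Choose a positive sequence $\delta\to0$ with $\E\ov(\bar X,\bar Y)\le\delta^2\rho$. Put
$\lambda=\sqrt{\log(1/\delta)}$ and $\Omega_0=\{\omega:\PP(\omega\in U)\le\delta\}$. Since $S$ and
$U$ are independent,
\begin{equation}\label{eq:rare}
\E\nu(S\cap U)\le\delta^2\rho,\qquad\E\nu(S\setminus\Omega_0)\le\delta\rho .
\end{equation}

{\bf Step 2.} (Choice of $T$).
Let $c(\omega)=\PP(\omega\in S)+\PP(\omega\in V)$, so that $\int c\,d\nu=O(\rho)$. Choose a finite
set $\Pi\subseteq\Omega_0$ which maximizes
\[
H(S\cap\Pi)-\lambda\sum_{\omega\in\Pi}c(\omega),
\]
and put $T=S\cap\Pi$. A maximizer exists, because the pair of events
$(\{\omega\in S\},\{\omega\in V\})$ takes finitely many values and repeating a value adds no
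entropy. Comparing $\Pi$ with $\emptyset$ and with $\Pi\cup\{\omega\}$, we obtain
\begin{equation}\label{eq:max}
\E|T|+\E|V\cap\Pi|\le\frac{\log n}{\lambda},\qquad
H(\one_{\omega\in S}\mid T)\le\lambda c(\omega)\quad(\omega\in\Omega_0).
\end{equation}

Enumerate $\Pi$ as $\omega_1,\omega_2,\dots$, and let $I_j=\one_{\omega_j\in S}$. As $X$ and $Y$
are independent, the chain rule gives
\[
H(T\setminus U)\ge H(T\setminus U\mid Y)
\ge\sum_j\PP(\omega_j\notin U)\,H(I_j\mid I_1,\dots,I_{j-1})\ge(1-\delta)H(T).
\]
Hence
\[
H(T\mid T\setminus U)=H(T)-H(T\setminus U)+H(T\setminus U\mid T)\le\delta\log n+\E|T| .
\]
By~\eqref{eq:sets}, $T\setminus U$ is a subset of $V\cap\Pi$, which is determined by $X-Y$. So
$H(T\setminus U\mid X-Y)\le\E|V\cap\Pi|$. Adding the last two bounds and using~\eqref{eq:max}, we get
\[
H(T\mid X-Y)\le(\delta+1/\lambda)\log n=o(\log n).
\]

{\bf Step 3.} (Reconstruction).
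Let $P=\{\omega\in\Omega_0:\PP(\omega\in S\mid T)\ge\sqrt\delta\}$. This set is a function of $T$,
so it is independent of $U$. Since $\E\nu(P)\le\delta^{-1/2}\E\nu(S)$,
\begin{equation}\label{eq:PU}
\E\nu(P\cap U)\le\delta\,\E\nu(P)=O(\sqrt\delta\,\rho).
\end{equation}
For $\omega\in\Omega_0$, the definition of conditional entropy gives
$H(\one_{\omega\in S}\mid T)\ge\frac12\lambda^2\,\PP(\omega\in S\setminus P)$. Integrating, and
using~\eqref{eq:rare} and~\eqref{eq:max}, we find
\begin{equation}\label{eq:SP}
\E\nu(S\setminus P)\le\delta\rho+O(\rho/\lambda).
\end{equation}
Now put $\hat S=P\cap V$, which is a function of $(X-Y,T)$. By~\eqref{eq:sets},
\[
S\setminus\hat S\subseteq(S\setminus P)\cup(S\cap U),\qquad
\hat S\setminus S\subseteq(P\cap U)\cup\big(V\setminus(S\cup U)\big).
\]
So $\E\nu(S\triangle\hat S)=o(\rho)$ by~\eqref{eq:sets}, \eqref{eq:rare}, \eqref{eq:PU}
and~\eqref{eq:SP}. Let $\xi_v$ be the length of $\{t:(v,t)\in\hat S\}$. Then
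$\|\bar X^+-\xi\|\le\nu(S\triangle\hat S)+1$, which completes the proof.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:sparse}}

\begin{proof}
Suppose that $(A,B)$ is deficient. We construct a set $G_+$ containing all but a proportion $o(1)$
of $A\times B$, and an equivalence relation $\sim_+$ on $G_+$, with three properties. First, $D$ is
constant on the classes. Second, there are at most $n^{o(1)}|A-B|$ classes. Third, uniformly over
$(a,b)\sim_+(a',b')$ in $G_+$,
\begin{equation}\label{eq:goal}
\ov(\bar a,\bar b)=o(\rho),\qquad\|\bar a^+-(\bar a')^+\|=o(\rho),\qquad
\|\bar b^+-(\bar b')^+\|=o(\rho).
\end{equation}
Given the first estimate in~\eqref{eq:goal}, each of the other two implies the remaining one,
by~\eqref{eq:poles}.

In case (a), take $G_+=A\times B$ and let $\sim_+$ be equality of $D$. The first and third estimates
are immediate.

In case (b), take $T$ and $\xi$ from Lemma~\ref{lem:decode}. By Markov's inequality there is a
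sequence $\gamma\to0$ such that all but a proportion $o(1)$ of the pairs $(a,b)$ satisfy
\[
\ov(\bar a,\bar b)\le\gamma\rho,\qquad
\|\bar a^+-\xi(a-b,T(a))\|\le\gamma\rho,\qquad
\PP\big(T=T(a)\mid X-Y=a-b\big)\ge n^{-\gamma}.
\]
Let $G_+$ consist of these pairs, and let $\sim_+$ be equality of $(a-b,T(a))$. There are at most
$n^\gamma|A-B|$ classes, and the first two estimates in~\eqref{eq:goal} hold.

The inversion symmetry gives a corresponding set $G_-$ and relation $\sim_-$ for $Q$ and the
negative parts, with at most $n^{o(1)}|A^{-1}-B^{-1}|$ classes. Every pair has
$R(\pi)\ge\rho\to\infty$. So for large $n$, Lemma~\ref{lem:count} applies to $G=G_+\cap G_-$, and
it gives
\[
(1-o(1))|A|^2|B|^2\le n^{1+o(1)}|A-B|\,|A^{-1}-B^{-1}| .
\]
This contradicts deficiency.
\end{proof}

\section{Appendix}

We include the standard reduction to number fields.

\begin{lemma}\label{lem:special}
Let $A,B$ be finite sets of nonzero elements of a field of characteristic zero. Then there are a
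number field $F$ and sets $A_*,B_*\subset F^\times$ with $|A_*|=|A|$, $|B_*|=|B|$,
\[
|A_*+B_*|\le|A+B|\qquad\text{and}\qquad|A_*^{-1}+B_*^{-1}|\le|A^{-1}+B^{-1}| .
\]
\end{lemma}

\begin{proof}
Let $\mathcal R$ be the $\Q$-algebra generated by the elements of $A\cup B$, their inverses, and the
inverses of their nonzero differences. It is finitely generated, so by the Nullstellensatz its
quotient $F$ by a maximal ideal is a number field. Units of $\mathcal R$ stay nonzero in $F$. Hence
the quotient map is injective on $A\cup B$, and it respects sums and the inverses of these elements.
Take $A_*$ and $B_*$ to be the images of $A$ and $B$.
\end{proof}

\end{document}
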